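\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\co}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Falt}{\mathrm{Falt}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ach}{\widehat{\mathrm{ch}}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Lie}{\mathrm{Lie}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
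\newtheorem{BigThm}{Theorem}
\renewcommand{\theBigThm}{\Alph{BigThm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Faltings heights of modular varieties]{Faltings heights of Hilbert and unitary modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a unitary Shimura variety attached to an arbitrary CM field, of any signature, compact or not. We express the Faltings height of $X$, up to logarithms of bad primes, through heights of CM abelian varieties and logarithmic derivatives of Artin $L$-functions at negative integers. This extends the averaged Colmez formula from dimension zero to all dimensions.

As an application, we obtain an exact formula for the height of the Hilbert modular varieties of every totally real field.
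\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The averaged Colmez formula in higher dimension}

Fix a CM field $E$ of degree $2d$, with maximal totally real subfield $F$ and quadratic character $\chi$. Write $\Gamma_\Q$ for the Galois group of $\Q^\alg\subset\C$. If $a$ is a locally constant function on $\Gamma_\Q$, let $a^0=\sum_\eta a(\eta)\eta$ be its average under conjugation, expanded in Artin characters, and put
\[
\tilde Z(s,a)=-\sum_\eta a(\eta)\Big(\frac{L'(s,\eta)}{L(s,\eta)}+\frac{\log f_\eta}{2}\Big),
\]
where $f_\eta$ is the conductor.

Colmez \cite{Col} showed that an abelian variety with complex multiplication by $\co_E$ and type $\Phi$ has Faltings height $\hgt(a_\Phi)$. Here $a_\Phi(g)=|\Phi\cap g\Phi|$, and $\hgt(a)$ is a linear function of $a^0$, which we normalize by $\hgt(1)=-\log 2\pi$. He conjectured that $\hgt(a)=\tilde Z(0,a)$. Andreatta, Goren, Howard and Madapusi Pera \cite[Theorem A]{AGHMP}, and independently Yuan and Zhang \cite{YZ}, proved this for $a=\sum_\Phi a_\Phi$. Equivalently,
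\begin{equation}\label{eq:avg}
\hgt(\Ind_F^\Q\chi)=\tilde Z(0,\Ind_F^\Q\chi).
\end{equation}

These abelian varieties are the points of the Shimura varieties attached to hermitian spaces of rank one over $E$. We treat hermitian spaces of any rank $N$. A CM type is then replaced by a \emph{signature}: a family of integers $r_\tau\ge0$, indexed by $\tau\in\Emb(E)=\mathrm{Hom}(E,\Q^\alg)$, with $r_\tau+r_{\bar\tau}=N$. In \S\ref{ss:defs} we define the Faltings height $h^\Falt(X)$ of a Shimura variety of signature $r$, its finite set of bad primes, and a number $h^\Col(r)$ made from the values of $\tilde Z$ at $s=0,-1,\dots,1-N$.

Fix a CM type $\Psi$. For any CM type $\Phi$, let $r^\Phi$ be obtained from $r$ by exchanging $r_\sigma$ and $r_{\bar\sigma}$ for all $\sigma\in\Psi\smallsetminus\Phi$.

\begin{BigThm}\label{A}
Let $r$ be any signature. For each CM type $\Phi$, let $X_\Phi$ be a unitary Shimura variety of signature $r^\Phi$, not necessarily compact. Then
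\[
\frac1{2^d}\sum_\Phi h^\Falt(X_\Phi)=\frac1{2^d}\sum_\Phi h^\Col(r^\Phi)
\]
up to a $\Q$-linear combination of the $\log p$ with $p$ bad for some $X_\Phi$.
\end{BigThm}

The case $N=1$, in which there is no error term, is \eqref{eq:avg}. That case is used in the proof. For Hilbert modular varieties we need no average, and we can remove the error term.

\begin{BigThm}\label{B}
Let $F$ be any totally real field, of degree $d$ and discriminant $D_F$. A Hilbert modular variety $X$ parametrizing abelian varieties of dimension $d$ with multiplication by $\co_F$ has height
\[
h^\Falt(X)=-\frac13\cdot\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac d6\cdot\frac{\zeta'(-1)}{\zeta(-1)}-\frac16\log D_F-\frac d4-\frac d2\log 2\pi .
\]
\end{BigThm}

\begin{remark}
For $d=1$, Theorem \ref{B} is due to Bost and K\"uhn \cite{Kuh}. For real quadratic fields of prime discriminant it is the formula of Bruinier, Burgos Gil and K\"uhn \cite{BBK}. Heights of Shimura curves were computed by Kudla, Rapoport and Yang \cite{KRY} and by Yuan \cite{Yua}. Unitary Shimura varieties of signature $(N-1,1)$ at one place and definite at all others were treated by Bruinier and Howard \cite{BH} for $F=\Q$, and by Guo \cite{Guo} for $F\ne\Q$. Those works depend on special divisors, which most of the varieties considered here do not have.
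\end{remark}

\begin{remark}
Formulas of this shape are predicted by the conjecture of Maillot and R\"ossler \cite{MR1,MR2}, which they prove for abelian schemes with multiplication by an abelian field. K\"ohler \cite{Koh} found an arithmetic proportionality principle for the full Hodge bundle. Feng, Yun and Zhang \cite{FYZ} proved function field analogues for moduli of shtukas.
\end{remark}

\subsection{Unitary Shimura varieties and their heights}\label{ss:defs}

Let $L$ be a projective $\co_E$-module of rank $N$, with a nondegenerate alternating form $\psi:L\times L\to\Z$ such that $\psi(ax,y)=\psi(x,\bar ay)$. A prime $p$ is \emph{good} if $\psi$ is perfect at $p$ and no prime of $F$ above $p$ ramifies in $E$. Otherwise it is \emph{bad}. A good prime may ramify in $F$, and may equal $2$.

Let $\mathcal D$ be the space of $E$-linear complex structures on $L_\R$ polarized by $\psi$. By a \emph{unitary Shimura variety} we mean the quotient $X$ of $\mathcal D$ by a neat congruence subgroup of $\mathrm{Aut}(L,\psi)$. It carries a polarized abelian scheme $A$ of relative dimension $dN$ with an action of $\co_E$, all defined over a number field $K$. The multiplicity of $\tau$ in $\Lie A$ is the signature $r_\tau$. Put $s_\tau=r_{\bar\tau}$, so that $X$ has dimension $D=\sum_{\sigma\in\Psi}r_\sigma s_\sigma$.

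After an alteration, $A$ extends to a semi-abelian scheme $G$ over a projective model $\cX$ over $\co_K$; see \cite{FC}. Let $\omega_G$ be its cotangent bundle along the identity. Giving $\det\omega_G$ the metric $\|s\|^2=|\int s\wedge\bar s|$, we set
\[
h^\Falt(X)=\frac{\widehat\deg\ \widehat c_1(\det\omega_G)^{D+1}}{[K:\Q]\,(D+1)\deg c_1(\det\omega_G)^D}.
\]
The metric is singular along the boundary, and the numerator is explained in \S\ref{ss:sing}. The height is independent of the level and of $\cX$. If $D=0$ it is the Faltings height of $A$, normalized as in \cite{AGHMP}.

To define $h^\Col$, take variables $x_{\sigma,1},\dots,x_{\sigma,r_\sigma}$ and $y_{\sigma,1},\dots,y_{\sigma,s_\sigma}$ for each $\sigma\in\Psi$. Let $P$ be the graded ring of rational polynomials symmetric in each of these $2d$ groups of variables. Let $\lambda$ be the sum of all the variables, and put
\[
e_{n,\sigma}=\sum_i\frac{x_{\sigma,i}^n}{n!},\qquad e_{n,\bar\sigma}=\sum_i\frac{y_{\sigma,i}^n}{n!},\qquad c_{n,\sigma}=e_{n,\sigma}+(-1)^ne_{n,\bar\sigma}.
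\]
The $c_{n,\sigma}$ with $1\le n\le N$ form a regular sequence. If $I$ is the ideal they generate, then $P/I$ is the cohomology ring of $\cG=\prod_{\sigma\in\Psi}\mathrm{Gr}(r_\sigma,N)$. Here the $x$'s are the Chern roots of the universal quotients, and the $y$'s those of the duals of the universal subbundles. Let $\int:P^D\to\Q$ be integration over $\cG$.

As $\dim\cG=D$, we can write
\begin{equation}\label{eq:beta}
\frac{\lambda^{D+1}}{(D+1)\int\lambda^D}=\sum_{\sigma\in\Psi}\sum_{n=1}^Nc_{n,\sigma}\beta_{n,\sigma},
\end{equation}
with the $\beta_{n,\sigma}$ unique modulo $I$. Define functions on $\Gamma_\Q$ by
\[
a_1(g)=\frac1N\sum_{\tau\in\Emb(E)}r_\tau r_{g\tau},\qquad a_n(g)=\sum_{\sigma\in\Psi}\int e_{n-1,g^{-1}\sigma}\,\beta_{n,\sigma}\quad(n\ge2).
\]

\begin{definition}
With $H_k=1+\frac12+\dots+\frac1k$ and $H_0=0$, set
\[
h^\Col(r)=\sum_{n=1}^N\Big(\tilde Z(1-n,a_n)-\frac{H_{n-1}}2\,a_n(1)\Big).
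\]
\end{definition}

Theorems \ref{A} and \ref{B} follow from a formula for a single variety.

\begin{BigThm}\label{C}
For every unitary Shimura variety $X$ of signature $r$,
\[
h^\Falt(X)-h^\Col(r)=\hgt(a_1)-\tilde Z(0,a_1)
\]
up to a $\Q$-linear combination of the $\log p$ with $p$ bad.
\end{BigThm}

\begin{remark}
The right side vanishes if $r_\sigma=s_\sigma$ for all $\sigma$, since $a_1$ is then constant. In general its vanishing is an instance of Colmez's conjecture, which is not proved here. We also do not compute the terms at bad primes. They are already nonzero for Shimura curves \cite{KRY}.
\end{remark}

\subsection{From positivity to the height formula}

We compare the arithmetic Chern numbers of the eigenbundles of $\omega_G$ with those of the universal bundles on $\cG$. The latter bundles are nef in the arithmetic sense, and the former are not.

In \S\ref{s:frob} we change the integral structure of the eigenbundles at all primes $p\le R$, so that they become nef in every characteristic up to an error $1/R$. The effect on the $n$-th Chern character is a partial sum of the Dirichlet series for $L'/L$ at $s=n$. This is a version in families of Colmez's calculation of $p$-adic periods \cite{Col}. The new lattices are modeled on those given by the Hodge--Tate period map \cite{Sch,PS}.

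The remaining failure of nefness, at algebraic points and along the boundary, is only $O(\log R)$ by \S\ref{s:chern}. In \S\ref{s:dual}, Zhang's inequality \cite{Zha} then shows that many of the new Chern numbers tend to those of $\cG$. By a symmetry argument, this determines all Chern numbers up to two constants for each $\sigma$. One of them is a CM height. Of the others, only one linear combination enters $h^\Falt(X)$, and we find it from K\"ohler's theorem on a curve that avoids the boundary.

As in \cite{AGHMP}, we remove one prime at a time from the error term. We write $a\approx_pb$ if $a-b$ is a $\Q$-linear combination of logarithms of primes other than $p$.

\section{Chern numbers of degenerating Hodge bundles}\label{s:chern}

This section contains the estimates needed at the boundary, and a consequence of the arithmetic Riemann--Roch theorem. The field $E$ plays no role.

All models are integral, flat and projective over $\co_K$. We write $\langle\,\cdot\,\rangle$ for the arithmetic degree divided by $[K:\Q]$, and $\int$ for the degree on the generic fiber. A real number $t$ also denotes the trivial line bundle with constant height $t$.

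We pass to alterations freely, dividing these numbers by the geometric degree. By \cite{dJ} we may assume that models are regular with geometrically connected fibers. The letter $C$ denotes constants which may change from line to line.

\subsection{Singular metrics}\label{ss:sing}

Consider a model whose generic fiber $Y$ has dimension $e$. Fix a K\"ahler form $\Omega$, an effective divisor $B\subset Y$, and a Green function $g_B=-\log\|1_B\|\ge2$. We write a metric on a line bundle as $e^{-u}\|\cdot\|_0$, with $\|\cdot\|_0$ a smooth reference metric, and call $u$ its \emph{weight}.

For bounded quasi-plurisubharmonic weights, arithmetic intersection numbers are defined by Bedford--Taylor theory. Changing one weight from $u$ to $u'$ adds the integral of $u'-u$ against the product of the other curvature currents.

\begin{lemma}\label{lem:CLN}
Take $e+1$ $\Q$-line bundles with reference curvatures between $-C\Omega$ and $C\Omega$. Let $u_i,u_i'$ be $C\Omega$-plurisubharmonic weights on them, bounded by $t\ge1$, with $|u_i-u_i'|\le1/T$ on $\{g_B\le T\}$. Then the two intersection numbers differ by $O(t^2/T)$, uniformly in the models.
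\end{lemma}

\begin{proof}
The difference is a combination of integrals $\int(u_i-u_i')\,d\mu$. Each $\mu$ is a product of $e$ positive currents of bounded mass, with potentials that are $O(t)$. Since $dd^cg_B$ is a smooth form minus $\delta_B$, integrating by parts $e$ times gives $\int g_B\,d\mu=O(t)$. Hence
\begin{equation}\label{eq:mass}
\mu\{g_B\ge T\}=O(t/T),
\end{equation}
and the lemma follows.
\end{proof}

Call a weight $u$ \emph{tame} if it is quasi-plurisubharmonic, continuous off $B$, and satisfies $u\ge-C\log g_B$. A \emph{truncation} of $u$ at level $T\ge2$ is a $C\Omega$-plurisubharmonic weight, bounded by $C\log T$, which is within $1/T$ of $u$ on $\{g_B\le T\}$. Here $C$ is independent of $T$. An example is $\max(u,-C\log T)$.

Compare the levels $T$ and $2T$ by Lemma \ref{lem:CLN}. It follows that intersection numbers of truncations converge, with error $O(\log^2T/T)$, to a limit independent of the truncations. This limit is multilinear, and is by definition the intersection number of the tame metrics. For $\det\omega_G$ it is the number defined in \cite{BKK}; see \cite{BF}.

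The next lemma is a quantitative case of Demailly's approximation theorem \cite{Dem}.

\begin{lemma}\label{lem:dem}
Let $\xi$ have a semipositive tame metric, and let $\mathcal L$ be sufficiently ample on $Y$. For every integer $m\ge2$, the bundle $\xi+\mathcal L/m$ has a continuous semipositive metric whose weight $v_m$ satisfies $-C\log m\le v_m\le0$.
\end{lemma}

\begin{proof}
Let $u$ be the tame weight and $y\in Y(\C)$. On a coordinate ball of fixed radius about $y$, choose a cutoff function $\theta$ equal to $1$ near $y$, and a frame $f$ of $m\xi+\mathcal L$ with $\log\|f\|_0=O(m)$.

Solve $\bar\partial w=\bar\partial(\theta f)$ by H\"ormander's estimate for the weight $mu+e\,\theta\log|z-y|$. The curvature condition holds once $\mathcal L$ is sufficiently ample, independently of $m$ and $y$. The square of the weighted $L^2$ norm of $w$ is at most
\[
C^m\int g_B^{Cm}\,\Omega^e\le(Cm)^{Cm}.
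\]
So $s=\theta f-w$ is holomorphic, with $s(y)=f(y)$. As $u$ is bounded above, the mean value inequality gives $\sup\|s\|_0\le(Cm)^{Cm}$.

Now take $v_m=\frac1m\log\sup_s\|s\|_0$, where $s$ runs over the sections of $m\xi+\mathcal L$ of supremum norm at most $1$.
\end{proof}

\subsection{Chern numbers}

Let $G$ be a semi-abelian scheme over a model $\cX$ of relative dimension $D$. Suppose that the locus in $\cX_K$ where $G$ is not abelian is a divisor $B$, and that $G$ is polarized on $\cX_K\smallsetminus B$. The polarization defines the Hodge metric on $\omega_G$. From now on we scale it so that
\begin{equation}\label{eq:norm}
\|s\|^2=(2\pi)^{-\dim G}\Big|\int s\wedge\bar s\,\Big|\qquad\text{on }\det\omega_G,
\end{equation}
where $\dim G$ is the relative dimension. This raises the height of $\det\omega_G$ by $\frac12\dim G\cdot\log2\pi$.

Let $\cE$ be a vector bundle on $\cX$ whose generic fiber is an orthogonal direct summand of such an $\omega_G$. Let $\xi=\co(1)$ on the bundle $\PP(\cE)$ of rank one quotients. Off $B$ the Hodge metric on $\xi$ is semipositive, by Griffiths' curvature formula, and its weight is $O(\log g_B)$ by \cite{Mum,FC}. A plurisubharmonic function of this growth extends across $B$. So the metrics on $\xi$ and $\det\cE$ are semipositive and tame.

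Let $h_j$ be the $j$-th complete symmetric polynomial in the Chern roots. Take bundles $\cE_i$ of ranks $m_i$, and integers $j_i\ge0$ with sum $D+1$. For smooth hermitian metrics, Mourougane \cite{Mou} shows that
\begin{equation}\label{eq:mou}
\Big\langle\prod_i\widehat\xi_i^{\,m_i-1+j_i}\Big\rangle=\Big\langle\prod_i\widehat h_{j_i}(\cE_i)\Big\rangle+\int\rho .
\end{equation}
The left side is computed on the fiber product of the $\PP(\cE_i)$, and $\rho$ is a polynomial in the Chern classes that depends only on the $m_i$ and $j_i$.

\begin{lemma}\label{lem:smooth}
Finitely many bundles $\cE$ as above admit sequences of smooth hermitian metrics along which all intersection numbers of the $\widehat\xi$ and $\widehat{\det}\,\cE$, on all such fiber products, converge to those of the Hodge metrics.
\end{lemma}

\begin{proof}
Let $q$ be the square of the Hodge norm on $\cE^\vee$, and $q_0$ that of a smooth hermitian norm. For large $C$, the hermitian form $q_T=q+T^{-C}q_0$ induces truncations at level $T$ on $\xi$ and $\det\cE$.

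Fix $T$. On each chart $U_\alpha$ of a finite cover, choose a smooth $\phi_\alpha$ such that $\phi_\alpha+\log q_T$ is plurisubharmonic on $\cE^\vee$. Convolve $e^{\phi_\alpha}q_T$ in the base variables, and divide by $e^{\phi_\alpha}$. This gives smooth hermitian forms $q_{\alpha,\epsilon}$ with the same curvature bound, comparable with $q_0$ uniformly in $\epsilon$.

If $\sum\theta_\alpha^2=1$ is a partition of unity, the weight of $\sum\theta_\alpha^2q_{\alpha,\epsilon}$ is $C_T\Omega$-plurisubharmonic by \cite[Lemma 3.5]{Dem}. These weights are uniformly bounded, and as $\epsilon\to0$ they tend to that of $q_T$ locally uniformly off $B$. The same holds for the determinants. Apply Lemma \ref{lem:CLN}, and take a diagonal sequence.
\end{proof}

By \eqref{eq:mou}, all arithmetic Chern numbers of the bundles $\cE$ converge along these sequences. We define the Chern numbers for the Hodge metrics as the limits. Then \eqref{eq:mou} holds for the Hodge metrics as well.

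\subsection{A lower bound for heights}

The following estimate uses Bost's slope method \cite{Bos}; compare the slope bounds in \cite{Gau}.

\begin{proposition}\label{prop:slope}
Let $G$ be a semi-abelian scheme over a projective variety $Z$ over $\Q^\alg$, and $h$ a Weil height for $\co(1)$ on $\PP(\omega_G)$. There are an ample height $h_Z\ge1$ on $Z$ and a constant $C$ such that
\[
h(y)\ge-\frac{h_Z(z)}m-C\log m
\]
for all integers $m\ge2$, all $z\in Z(\Q^\alg)$, and all $y$ above $z$.
\end{proposition}

\begin{proof}
First consider an abelian variety $A$ of dimension $n$ with a symmetric ample line bundle $\mathcal N$ of fixed degree, and a line $\ell\subset\Lie A$. Give $\Lie A$ its stable N\'eron lattice and the metric of $\mathcal N$. By \cite[\S4]{Bos}, the sections of $\mathcal N^{3m}$ on a Moret-Bailly model form a semistable hermitian bundle $W$ for the $L^2$ norm. Its slope is at least $-\frac12h^\Falt(A)-C$, and the fiber of $\mathcal N^{3m}$ at the origin has degree zero.

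For $\partial\in\ell$, the Wronskian $\det(\partial^is_j(0))_{0\le i,j\le m}$ defines a map
\[
\textstyle\bigwedge^{m+1}W\to(\ell^\vee)^{\otimes m(m+1)/2}.
\]
It is integral at all finite places. It factors through the determinant of the quotient of $W$ given by $m$-jets along $\ell$. It is nonzero because $\mathcal N^3$ is very ample.

At a complex place, let $\varrho$ be the minimum of $1$ and the length of a shortest nonzero period. Cauchy's inequalities on a ball of radius $m^{-1/2}$ bound the logarithm of the norm of the map by $Cm^2\log m+Cm\log(1/\varrho)$. By the matrix lemma \cite{Aut}, the mean of $\varrho^{-2}$ over the complex places is at most $C\max(1,h^\Falt(A))$. Semistability now gives, for the normalized degree,
\[
\widehat\deg\,\ell^\vee\ge-\frac Cm\max(1,h^\Falt(A))-C\log m .
\]
Tame weights are bounded above, so heights for Hodge metrics are bounded above by Weil heights, up to a constant. The proposition therefore holds over any open set where $G$ is abelian and polarized.

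By noetherian induction, it remains to prove the bound on some dense open subset $U$ of an irreducible $Z$. We may pass to an alteration. So assume that $Z$ is normal, and that $G|_U$ is an extension of a polarized abelian scheme by a split torus $T$. Assume also that this abelian scheme extends to a semi-abelian scheme $G'$ over $Z$.

The maps $T\to G\to G'$ extend over $Z$ by \cite[I.2.7]{FC}. The first is injective on every fiber, because $G[k]$ is \'etale and separated for all $k$. We get maps $\omega_{G'}\to\omega_G\to\omega_T$, exact over $U$, of which the second is surjective everywhere.

Let $y$ be a rank one quotient of $\omega_{G,z}$, with $z\in U$. If it is nonzero on $\omega_{G',z}$, its height is at least that of the resulting point of $\PP(\omega_{G'})$, up to a constant, and the abelian case applies. Otherwise $y$ lies on $\PP(\omega_T)$, where $h$ is bounded below because $\omega_T$ is trivial.
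\end{proof}

\subsection{The second Chern character}

\begin{proposition}\label{prop:RR}
Let $G$ be a semi-abelian scheme over a model of relative dimension one. Suppose that over $\Z_{(p)}$ it is abelian, with a polarization of degree prime to $p$. Then
\[
\langle\ach_2(\omega_G)\rangle\approx_p-\frac12\Big(\frac{\zeta'(-1)}{\zeta(-1)}+\frac12\Big)\int c_1(\omega_G).
\]
\end{proposition}

\begin{proof}
After a finite cover and an isogeny of degree prime to $p$, the polarization is principal. Multiplying by a constant abelian scheme, we may take the relative dimension $n$ to be large. Let $\mathcal A$ be the Siegel moduli scheme of level $4$ over $\Z[i,1/2]$ if $p$ is odd, and of level $3$ over $\Z[\zeta_3,1/3]$ if $p=2$. After another cover, $G$ comes from $\mathcal A$ away from finitely many primes other than $p$.

By K\"ohler's theorem \cite[\S3]{Koh}, there is a real number $c$ such that $\ach_2(\omega)=c\cdot\widehat c_1(\omega)$ in the rational arithmetic Chow group of $\mathcal A[1/2]$. (The fixed point formula assumed there has since been proved \cite{Tan,GRS}; see also \cite{MR2}.) For odd $p$ it follows that
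\begin{equation}\label{eq:c}
\langle\ach_2(\omega_G)\rangle\approx_pc\int c_1(\omega_G),
\end{equation}
with $c$ independent of $G$.

For $p=2$, the two sides of K\"ohler's identity differ on $\mathcal A$ by a $\Q$-divisor on the smooth fiber at $2$. Because $\mathcal A$ has a relative normal crossings compactification \cite{FC}, that geometric fiber has the same $\ell$-adic $H^2$ as the complex one. For large $n$ this space is spanned by $c_1(\omega)$, by \cite{Bor}. So on complete curves the divisor is numerically a fixed multiple of $c_1(\omega)$, and \eqref{eq:c} holds after changing $c$.

To find $c$, use the product of a constant abelian scheme with the abelian surface over a compact Shimura curve over $\Q$ of discriminant prime to $p$. At $p$ and at infinity, the Hodge bundle of the surface is a line bundle tensored with a constant bundle. Hence $\langle\ach_2\rangle\approx_p\frac14\langle\widehat c_1^{\,2}\rangle$. By \cite[Theorem 1.0.5]{KRY}, or \cite[Theorem 1.1]{Yua}, the metric \eqref{eq:norm} satisfies
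\[
\langle\widehat c_1^{\,2}\rangle\approx_p-2\Big(\frac{\zeta'(-1)}{\zeta(-1)}+\frac12\Big)\int c_1.\qedhere
\]
\end{proof}

\section{Frobenius lattices}\label{s:frob}

We return to the semi-abelian scheme $G\to\cX$ of \S\ref{ss:defs}, and let $G^\vee$ be the semi-abelian extension of the dual of $A$. Assume that $K$ contains all conjugates of $E$. The aim of this section is Theorem \ref{thm:lat}, which is the source of the $L$-functions.

\subsection{Eigenbundles}

Choose an ordering $\tau_1<\dots<\tau_{2d}$ of $\Emb(E)$ in which conjugate embeddings are adjacent. Let $\omega^i\subset\omega_G$ be the saturation of the sum of the eigenspaces for $\tau_1,\dots,\tau_i$. After modifying $\cX$, these are subbundles. Put $\omega_{\tau_i}=\omega^i/\omega^{i-1}$.

Define $\eta_\tau$ in the same way from $\omega_{G^\vee}$, with $\co_E$ acting through dual endomorphisms. The bundles $\omega_\tau$ and $\eta_\tau$ have ranks $r_\tau$ and $s_\tau$, and carry Hodge metrics. Set
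\[
\cV_\tau=\omega_\tau\oplus\eta_\tau^\vee .
\]
The eigenspaces are orthogonal, so $\omega_G$ and $\bigoplus_\tau\omega_\tau$ have the same arithmetic Chern numbers.

\begin{lemma}\label{lem:pol}
If $p$ is good, the polarization induces isomorphisms $\eta_\tau\simeq\omega_{\bar\tau}$ over $\Z_{(p)}$. They multiply norms by a constant whose logarithm is $\approx_p0$.
\end{lemma}

\begin{proof}
The polarization gives an isomorphism $\omega_{G^\vee}\simeq\omega_G$ over $\Z_{(p)}$, which multiplies norms by a rational power of its degree. It carries our flag to the flag for the ordering with every conjugate pair reversed. But $\tau$ and $\bar\tau$ are incongruent at all places above $p$. So the subquotient belonging to such a pair is the direct sum of its two eigenbundles, and their order is irrelevant.
\end{proof}

Let $a_{\sigma,\tau}$ be the characteristic function of $\{g\in\Gamma_\Q:g\sigma=\tau\}$. Write $a^0_{\sigma,\tau}(\Fr_p^j)$ for the mean of $a^0_{\sigma,\tau}$ over the inertia coset of the $j$-th power of arithmetic Frobenius.

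Extend $\log f$ linearly from characters to all $a$, through $a^0$. For $\sigma\ne\tau$ put $\mu(\sigma,\tau)=-\log f(a_{\sigma,\tau})$. By \cite[Lemme I.2.4]{Col}, recalled in \cite[\S9.4]{AGHMP}, the coefficient of $\log p$ in $\mu(\sigma,\tau)$ is the mean of $v_p(\sigma\pi-\tau\pi)$ over all embeddings $\Q^\alg\to\C_p$. Here $\pi$ is a uniformizer at the prime induced by $\sigma$, and the term is read as zero unless $\sigma$ and $\tau$ are congruent. Define
\[
b_{n,R}(\sigma,\tau)=\sum_{\substack{p^j\le R\\ j\ge1}}\frac{a^0_{\sigma,\tau}(\Fr_p^j)\log p}{p^{jn}}+\begin{cases}\mu(\sigma,\tau)&\text{if }\tau>\sigma\\0&\text{otherwise.}\end{cases}
\]

\begin{theorem}\label{thm:lat}
For $n\ge1$, the class $\ch_n(\cV_\sigma)$ has degree zero on every $n$-dimensional cycle in a closed fiber of $\cX$.

Moreover, there is an ample line bundle $\mathcal L_0$ on $\cX$ with the following property. For every integer $R>|D_E|$, some alteration of $\cX$ carries bundles $\omega_\sigma^R$ and $\eta_\sigma^R$, with the same generic fibers and metrics as $\omega_\sigma$ and $\eta_\sigma$, such that:
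\begin{enumerate}
\item The old and new lattices agree above $p>R$. Above $p\le R$ they differ at most by a scalar of valuation $\frac1{p-1}+v_p(D_E)$.
\item The twists of $\omega_\sigma^R$ and $\eta_\sigma^R$ by $\mathcal L_0/R$ are nef on all closed fibers.
\item Put $\cV_\sigma^R=\omega_\sigma^R\oplus(\eta_\sigma^R)^\vee$. For $n\ge1$, and any polynomial $\beta$ of degree $D+1-n$ in the Chern classes of the old and new bundles,
\[
\big\langle\big(\ach_n(\cV_\sigma^R)-\ach_n(\cV_\sigma)\big)\widehat\beta\,\big\rangle=\sum_\tau b_{n,R}(\sigma,\tau)\int\ch_{n-1}(\omega_\tau)\,\beta .
\]
\end{enumerate}
\end{theorem}

The proof takes up the rest of this section.

\subsection{The $p$-divisible group at the boundary}

Let $\cX^+$ be the normalization of $\cX$ in an algebraic closure of its function field.

\begin{lemma}\label{lem:BT}
The generic fiber of $A[p^\infty]$ extends to a $p$-divisible group $\cH$ over $\cX^+$ with an action of $\co_E$, such that $\omega_\cH=\omega_G$ and $\omega_{\cH^\vee}=\omega_{G^\vee}$.
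\end{lemma}

\begin{proof}
Fix $k$, and pass to a normal finite cover over whose function field all $p^k$-torsion points of $A$ and its dual are rational. Let $\Delta$ be the group of these points of $A$.

The scheme $G[p^k]$ is flat, separated and quasi-finite. By Zariski's main theorem, each of its irreducible components is a section over an open set. Let $\Delta_x\subset\Delta$ consist of the points that extend to sections near a given point $x$. Near $x$, the closure $G_x$ of $\Delta_x$ is then a finite flat subgroup, open and closed in $G[p^k]$.

Near $x$, define $\cH_k$ as the disjoint union of the translates of $G_x$ indexed by $\Delta/\Delta_x$. For $x'$ near $x$, the group $G_{x'}$ is a disjoint union of translates of $G_x$. So these models glue to a finite flat group scheme. It is functorial in $G$, and agrees with $G[p^k]$ near the identity section.

Over a completed strictly henselian local ring, $A$ is the quotient of its Raynaud extension $\tilde G$ by a lattice $Q$. Then $\cH_k\simeq\tilde G[p^k]\times Q/p^kQ$. Torsion points and the Weil pairing are those of the $1$-motive $[Q\to\tilde G]$, by \cite[III.7]{FC}. Thus the $\cH_k$ form a $p$-divisible group over $\cX^+$, and the Weil pairing extends to the models for $G$ and $G^\vee$. It is perfect, being so on the toric, abelian and constant subquotients.
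\end{proof}

\subsection{A chain of Dieudonn\'e modules}

Fix an embedding $\Q^\alg\to\C_p$, and let $\widehat\cX$ be the $p$-adic completion of $\cX^+$ at this place. It is covered by formal spectra of $p$-torsion free perfectoid $\co_{\C_p}$-algebras $S$. Let $\varpi\in W(\co_{\C_p}^\flat)$ generate the kernel of Fontaine's map $\theta$.

Dieudonn\'e theory over perfectoid rings (\cite{Lau}, \cite[Theorem 17.5.2]{SW}, \cite[\S4]{ALB}) attaches to $\cH$ a finite projective $W(S^\flat)$-module $M_1$. It is contravariant in $\cH$ and compatible with base change. Frobenius embeds $M_0=\varphi^*M_1$ in $M_1$, and by Lemma \ref{lem:BT}
\[
\varpi M_1\subset M_0,\qquad M_1/M_0\simeq\omega_G,\qquad M_0/\varpi M_1\simeq\omega_{G^\vee}^\vee .
\]

The module $M_1$ is projective over $\A=W(S^\flat)\otimes_\Z\co_E$. Indeed, this can be checked after base change to $W(k)$ for the residue fields $k$ at closed points, and there $M_1$ is torsion free over a product of discrete valuation rings.

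The ring $\A$ has one factor for each homomorphism $\co_E\to\mathbb F_p^\alg$. The map $\theta_\tau=\theta\otimes\tau:\A\to S$ passes through the factor given by the reduction of $\tau$. Its kernel is generated by the nonzero divisor $\varpi_\tau$ which equals $\pi-[(\tau\pi)^\flat]$ in that factor and $1$ in the others. The product of the $\varpi_\tau$ is a unit multiple of $\varpi$.

For $(j,\tau)\ne(0,\sigma)$, the element
\[
z_{j,\tau}=\theta_\sigma(\varphi^{-j}\varpi_\tau)\in\co_{\C_p}
\]
is a unit unless $\tau$ is congruent to $\Fr_p^j\sigma$. In that case, if $e_\sigma$ is the ramification index of the prime induced by $\sigma$,
\begin{equation}\label{eq:val}
v_p(z_{0,\tau})=v_p(\sigma\pi-\tau\pi),\qquad v_p(z_{j,\tau})=\frac1{e_\sigma p^j}\quad(j\ge1).
\end{equation}
Note that $1/e_\sigma$ is then the mean of $a_{\sigma,\tau}$ on the inertia coset of $\Fr_p^j$.

Let $M^i\subset M_1$ be the preimage of $\omega^i$. Each $\omega_\tau$ is projective over $\A/\varpi_\tau$, so all the $M^i$ are projective over $\A$. The modules $\varpi_{\tau_1}\cdots\varpi_{\tau_i}M^i$ induce a filtration of $M_0/\varpi M_1$, whose graded pieces are the vector bundles $M^{i-1}/\varpi_{\tau_i}M^i$. The ring $\co_E$ acts on the $i$-th piece through $\tau_i$. This filtration is therefore dual to the flag in $\omega_{G^\vee}$, and we have exact sequences
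\begin{equation}\label{eq:ext}
\begin{gathered}
0\to\eta_{\tau_i}^\vee\to M^i/\varpi_{\tau_i}M^i\to\omega_{\tau_i}\to0,\\
0\to\omega_{\tau_i}\to M^{i-1}/\varpi_{\tau_i}M^{i-1}\to\eta_{\tau_i}^\vee\to0 .
\end{gathered}
\end{equation}

Put $M_j=(\varphi^{-j})^*M_0$. Pulling back the $M^i$ refines each inclusion $M_j\subset M_{j+1}$ into steps with quotients $(\varphi^{-j})^*\omega_\tau$.

Fix $\sigma=\tau_i$ and $J\ge0$. Reduce the refined chain from $M^i$ to $M_{J+1}$ modulo $\varpi_\sigma$. The result is a chain of vector bundles on $\widehat\cX$,
\begin{equation}\label{eq:chain}
\cM'=M^i/\varpi_\sigma M^i\ \subset\cdots\subset\ \cM=M_{J+1}/\varpi_\sigma M_{J+1}.
\end{equation}
Its steps are indexed by the pairs $(0,\tau)$ with $\tau>\sigma$ and the pairs $(j,\tau)$ with $1\le j\le J$. The step $(j,\tau)$ is injective, since it is a factor of multiplication by $z_{j,\tau}\ne0$. Its cokernel is a vector bundle on the locus $z_{j,\tau}=0$. If $z_{j,\tau}$ is not a unit, the $j$-th Frobenius pullback of this bundle on the reduced closed fiber is $\omega_\tau$.

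\subsection{Proof of Theorem \ref{thm:lat}}

Finitely presented sheaves on $\widehat\cX$ killed by a power of $p$ come from a finite cover of $\cX$, as do finitely many maps and local presentations. All intersection numbers below are taken on such a cover.

On the reduced closed fiber, each step of \eqref{eq:chain} has locally free kernel and cokernel, isomorphic to each other. So $\cM$ has the class of $\cV_\sigma$ in $K_0$ of that fiber, by \eqref{eq:ext}.

Let $\tau$ be the first embedding congruent to $\Fr_p^{J+1}\sigma$. On the reduced closed fiber, the $(J+1)$-st Frobenius pullback of $\cM$ is $M_0/\varpi_\tau M_0$. By the choice of $\tau$ and \eqref{eq:ext}, this is an extension of $\eta_\tau^\vee$ by $\omega_\tau$. Hence the degree of $\ch_n(\cV_\sigma)$ on a vertical cycle is $p^{-n(J+1)}$ times that of $\ch_n(\cV_\tau)$. Letting $J\to\infty$ proves the first assertion.

Now choose $J$ with $p^J\le R<p^{J+1}$. Let $\omega_\sigma^R$ be the image of $\cM$ in $\omega_\sigma[1/p]$, and let $(\eta_\sigma^R)^\vee$ be the kernel of $\cM\to\omega_\sigma^R$. These lattices contain $\omega_\sigma$ and $\eta_\sigma^\vee$, with quotients killed by the product of the $z_{j,\tau}$. After a finite cover and a vertical blow-up, they come from vector bundles on the model.

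If $p>R$, all the $z_{j,\tau}$ that occur are units, and nothing changes. For $p\le R$, the construction for one embedding $\Q^\alg\to\C_p$ serves for all embeddings inducing the same place on some number field. So finitely many constructions suffice, and we take a common alteration. Statement (1) follows from \eqref{eq:val}.

Choose $\mathcal L_0$ so that all $\omega_\tau$, $\eta_\tau$ and their duals become globally generated after twisting by it. By the description of its Frobenius pullback, both $\cM$ and $\cM^\vee$ become nef on the closed fiber after twisting by $\mathcal L_0/p^{J+1}$. The bundles $\omega_\sigma^R$ and $\eta_\sigma^R$ are quotients of these, which gives (2).

By \cite{GS}, the left side of (3) is a sum over finite places. The term at a place is the degree of $\beta$ times the localized Chern character $\ch_n$ of $\cV_\sigma^R/\cV_\sigma$, multiplied by $\log p$. This holds for all smooth metrics, and so for the Hodge metrics.

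The localized Chern character is additive. We may therefore replace $\cV_\sigma^R/\cV_\sigma$ by $\cM/\cM'$, and then by the cokernels in \eqref{eq:chain}. Each cokernel is a vector bundle on a principal divisor. By Riemann--Roch for that divisor \cite[\S18.1]{Ful}, the step $(j,\tau)$ contributes
\[
v_p(z_{j,\tau})\log p\cdot p^{-j(n-1)}\int\ch_{n-1}(\omega_\tau)\,\beta .
\]
Here we used flatness to move the degree to the generic fiber. Insert \eqref{eq:val}, average over the embeddings $\Q^\alg\to\C_p$, and sum over $p$. This proves (3). \qed

\section{Comparison with the compact dual}\label{s:dual}

In this section we compute the arithmetic Chern numbers of the eigenbundles. The result is Theorem \ref{thm:chern}.

We evaluate elements of $P$ on $\cX$ by letting $x_{\sigma,i}$ and $y_{\sigma,i}$ be the Chern roots of $\omega_\sigma$ and $\eta_\sigma$. On the generic fiber, $e_{n,\tau}$ becomes $\ch_n(\omega_\tau)$ for every $\tau$. By Mumford's proportionality theorem \cite{Mum}, the resulting degree on $P^D$ is a positive rational multiple of integration over $\cG$. We divide all geometric and arithmetic degrees on $\cX$ by this multiple.

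Let $\Lambda$, $\Lambda_R$ and $\Lambda_\cG$ be the linear forms on $P^{D+1}$ given by the arithmetic Chern numbers of, respectively, the bundles $\omega_\sigma,\eta_\sigma$, the bundles $\omega_\sigma^R,\eta_\sigma^R$, and the universal bundles on $\cG$ over $\Z$ with their standard metrics. The known Bott--Chern forms of the universal sequence \cite{Tam} give
\begin{equation}\label{eq:tam}
\Lambda_\cG(c_{n,\sigma}\beta)=\frac{H_{n-1}}2\int e_{n-1,\sigma}\,\beta .
\end{equation}

Changing the lattices inside $\beta$ changes it by a vertical class, which $\ch_n(\cV_\sigma)$ annihilates. So Theorem \ref{thm:lat} gives
\begin{equation}\label{eq:change}
(\Lambda_R-\Lambda)(c_{n,\sigma}\beta)=\sum_\tau b_{n,R}(\sigma,\tau)\int e_{n-1,\tau}\,\beta .
\end{equation}

\subsection{Determinants}

\begin{lemma}\label{lem:det}
A positive power of the hermitian line bundle $\det\cV_\sigma$ is pulled back from $\mathrm{Spec}(\co_K)$. In particular, $\det\cV_\sigma$ has the same height $t_\sigma$ at all points, and $\Lambda(c_{1,\sigma}\beta)=t_\sigma\int\beta$.
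\end{lemma}

\begin{proof}
The monodromy of $\bigwedge^N_EH^1(A,\Q)$ takes values in units of $E$ whose conjugates all have absolute value one. It is therefore finite. So, at each complex place, a power of $\det\cV_\sigma$ has a holomorphic section of constant nonzero norm off the boundary. As the weights are $O(\log g_B)$, this section extends to a trivialization.

Thus a power of $\det\cV_\sigma$ is $\co(V)$ with constant metrics, for a vertical divisor $V$. By Theorem \ref{thm:lat}, $V$ is numerically trivial on the fibers, which are connected. By Zariski's lemma it is a rational combination of fibers.
\end{proof}

\subsection{Vanishing on the walls}

Call $\sigma\in\Psi$ \emph{indefinite} if $r_\sigma s_\sigma\ne0$. For such a $\sigma$, a \emph{$\sigma$-wall monomial} is a product of polynomials $h_j$, with $j\ge0$, of the following form. It has $r_\sigma-1$ factors in the $x_{\sigma,i}$ and $s_\sigma-1$ factors in the $y_{\sigma,i}$. In every other group of variables, it has as many factors as there are variables.

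By the Jacobi--Trudi and Pieri formulas, products of $k$ polynomials $h_j$ span the same space as the Schur polynomials $S_\nu$ with at most $k$ rows.

On $\mathrm{Gr}(r,N)$, the integral of $S_\nu(x)S_{\nu'}(y)$ vanishes unless $\nu$ and the transpose of $\nu'$ are complementary in the $r\times s$ rectangle. If $\nu$ has fewer than $r$ rows, this forces $\nu'$ to have $s$ rows. Therefore
\begin{equation}\label{eq:wall}
\int\alpha=0\quad\text{for every wall monomial }\alpha\text{ of degree }D.
\end{equation}

\begin{proposition}\label{prop:wall}
If $\alpha$ is a wall monomial of degree $D+1$, then $\Lambda_R(\alpha)\to\Lambda_\cG(\alpha)$ as $R\to\infty$.
\end{proposition}

\begin{proof}
Let $Y\to\cX_K$ be the fiber product of projective bundles with one factor for each factor of $\alpha$. Let $e=\dim Y$, and let $\xi_i$ be the tautological line bundles. By \eqref{eq:wall}, all monomials of degree $e$ in the $\xi_i$ have degree zero.

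Write $\widehat\xi_i^R$ for the models given by Theorem \ref{thm:lat}, with their Hodge metrics. By \eqref{eq:mou}, it suffices to show that monomials of degree $e+1$ in the $\widehat\xi_i^R$ tend to zero, and that their analogues over $\cG$ vanish.

Recall that a hermitian $\Q$-line bundle is \emph{nef} if it has semipositive curvature, is nef on closed fibers, and has nonnegative height at all algebraic points. Intersection numbers of nef bundles are nonnegative. By Zhang's inequality \cite[Theorem 5.2]{Zha}, a nef $\widehat{\mathcal N}$ whose height is at most $t$ on a Zariski dense set satisfies
\begin{equation}\label{eq:zhang}
\langle\widehat{\mathcal N}^{e+1}\rangle\le(e+1)\,t\int\mathcal N^e .
\end{equation}
Over $\cG$ the $\widehat\xi_i$ are nef. Applying \eqref{eq:zhang} to their sum proves the required vanishing there.

Fix a nef hermitian line bundle $\widehat{\mathcal L}$ on a model of $Y$. Take it ample enough for Lemma \ref{lem:dem}, with $\mathcal L-\mathcal L_0$ nef on closed fibers, and with height at least the function $h_Z$ of Proposition \ref{prop:slope}, for both $G$ and $G^\vee$.

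Let $u_i$ be the Hodge weight of $\xi_i$, and $v_{i,R}$ the weight of Lemma \ref{lem:dem}. For large $C$, the weight
\[
\max(u_i,\,v_{i,R}-C\log R)
\]
is a truncation of $u_i$ at level $R$, and makes $\xi_i+\mathcal L/R$ semipositive. Using it in place of $u_i$ changes intersection numbers by $O(\log^2R/R)$. As $\xi_i+\mathcal L/R$ is ample, this weight is a decreasing limit of smooth weights with the same positivity. So, with the same error, we may use a smooth weight of size $O(\log R)$. Put
\[
\widehat{\mathcal N}_i=\widehat\xi_i^R+\widehat{\mathcal L}/R+C'\log R .
\]

Since $\sum_{p\le R}\log p/(p-1)=O(\log R)$, part (1) of Theorem \ref{thm:lat} shows that the height for $\widehat\xi_i^R$ is within $O(\log R)$ of a fixed Weil height. By Proposition \ref{prop:slope} with $m=R$, and part (2) of the theorem, $\widehat{\mathcal N}_i$ is nef for some $C'$ independent of $R$.

The variety $Y$ has a Zariski dense set of points of bounded height, on which the height for $\widehat{\mathcal N}_i$ is $O(\log R)$. Also $\int(\sum\mathcal N_i)^e=O(1/R)$. Apply \eqref{eq:zhang} to $\sum\widehat{\mathcal N}_i$ and to $\widehat{\mathcal L}+\sum\widehat{\mathcal N}_i$. We find that monomials of degree $e+1$ in the $\widehat{\mathcal N}_i$ are $O(\log R/R)$, and that those which also involve $\widehat{\mathcal L}$ are $O(\log R)$.

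Hence monomials in the classes $\widehat{\mathcal N}_i-\widehat{\mathcal L}/R=\widehat\xi_i^R+C'\log R$ are $O(\log R/R)$. The constants $C'\log R$ contribute nothing, because they multiply geometric monomials in the $\xi_i$.
\end{proof}

\subsection{Alternating polynomials}

Let $\partial_\sigma^x=\sum_i\partial/\partial x_{\sigma,i}$, and define $\partial_\sigma^y$ likewise. Put
\[
\partial_\sigma=\frac{\partial_\sigma^x-\partial_\sigma^y}N,\qquad\partial_\sigma'=\frac{s_\sigma\partial_\sigma^x+r_\sigma\partial_\sigma^y}N .
\]
These derivations send each $h_j$ to a multiple of $h_{j-1}$, so they preserve the span of the wall monomials. They kill $c_{n,\tau}$ for $\tau\ne\sigma$. Modulo $I$, for $n\ge2$,
\begin{equation}\label{eq:der}
\partial_\sigma c_{1,\sigma}=1,\quad\partial_\sigma c_{n,\sigma}=0,\quad\partial_\sigma'c_{1,\sigma}=0,\quad\partial_\sigma'c_{n,\sigma}=e_{n-1,\sigma}.
\end{equation}

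\begin{lemma}\label{lem:alt}
Suppose a linear form $\delta$ on $P^{D+1}$ vanishes on all wall monomials and on all multiples of the $c_{1,\sigma}$. Then it is a linear combination of the forms $\alpha\mapsto\int\partial_\sigma'\alpha$, with $\sigma$ indefinite.
\end{lemma}

\begin{proof}
The listed forms satisfy the hypotheses, by \eqref{eq:wall} and \eqref{eq:der}. Evaluating them on the $c_{2,\sigma}\lambda^{D-1}$ shows that they are independent. So it suffices to bound the dimension of the space of all $\delta$.

Introduce variables $u_{\sigma,i}$ and $v_{\sigma,i}$ dual to $x_{\sigma,i}$ and $y_{\sigma,i}$. With $V$ denoting the Vandermonde product, put
\[
\Theta=\delta\bigg(\prod_{\sigma\in\Psi}\frac{\det(e^{u_{\sigma,i}x_{\sigma,j}})}{V(x_\sigma)}\cdot\frac{\det(e^{v_{\sigma,i}y_{\sigma,j}})}{V(y_\sigma)}\bigg),
\]
where $\delta$ is applied to the part of degree $D+1$. In $m$ variables one has
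\[
\frac{\det(e^{u_ix_j})}{V(x)}=\sum_\nu S_\nu(x)\,\frac{\det(u_i^{\nu_j+m-j})}{\prod_j(\nu_j+m-j)!}.
\]
Thus $\Theta$ determines $\delta$, and is alternating in each group of variables. It is homogeneous of degree
\[
D+1+\sum_\sigma\Big[\binom{r_\sigma}2+\binom{s_\sigma}2\Big]=d\binom N2+1 .
\]

Setting $u_m=0$ in the expansion kills the terms in which $\nu$ has $m$ rows. So for indefinite $\sigma$, the polynomial $\Theta$ vanishes when $u_{\sigma,r_\sigma}=v_{\sigma,s_\sigma}=0$.

The translation $(u_\sigma,v_\sigma)\mapsto(u_\sigma+t,v_\sigma-t)$ multiplies the argument of $\delta$ by $e^{tc_{1,\sigma}}$, and so fixes $\Theta$. Hence $\Theta$ vanishes on the hyperplane $u_{\sigma,r_\sigma}+v_{\sigma,s_\sigma}=0$. Being alternating, it is divisible by
\[
\prod_\sigma V(u_\sigma)V(v_\sigma)\prod_{i,j}(u_{\sigma,i}+v_{\sigma,j}),
\]
which has degree $d\binom N2$. The quotient is a linear form, symmetric in each group and invariant under the translations. The space of such forms has one dimension for each indefinite $\sigma$.
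\end{proof}

\subsection{The Chern number formula}

Let $\overline\Lambda$ and $\bar t_\sigma$ be the means of $\Lambda$ and $t_\sigma$ over all orderings of $\Emb(E)$ in which conjugates are adjacent.

\begin{theorem}\label{thm:chern}
There are real numbers $k_\sigma$, for $\sigma\in\Psi$, with the following property. If $n\ge2$, $\beta\in P^{D+1-n}$, and $a(g)=\int e_{n-1,g^{-1}\sigma}\,\beta$, then
\[
\overline\Lambda(c_{n,\sigma}\beta)=\tilde Z(1-n,a)+\Big(k_\sigma-\frac{H_{n-1}}2\Big)a(1).
\]
If $X$ is compact or $d(N-1)\ge2$, then $\sum_\sigma r_\sigma s_\sigma k_\sigma\approx_p0$ for every good $p$.
\end{theorem}

For the last assertion we extend Proposition \ref{prop:RR} to $\cX$.

\begin{lemma}\label{lem:curve}
Assume that $D\ge1$, and that $X$ is compact or $d(N-1)\ge2$. For good $p$,
\[
\langle\ach_2(\omega_G)\,\widehat c_1(\omega_G)^{D-1}\rangle\approx_p-\frac12\Big(\frac{\zeta'(-1)}{\zeta(-1)}+\frac12\Big)\int\lambda^D .
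\]
\end{lemma}

\begin{proof}
We may assume that $\cX_{\Z_{(p)}}$ maps to the integral minimal compactification of $X$. A power of $\det\omega_G$ descends to an ample bundle on the latter, and its boundary strata are flat over $\Z_{(p)}$; see \cite{Lan,MP}. If the boundary is nonempty, its largest strata have signatures $(r_\sigma-1,s_\sigma-1)$. Its codimension is then $d(N-1)\ge2$.

By prime avoidance, choose sections $f_1,\dots,f_{D-1}$ of some $(\det\omega_G)^k$ which intersect properly on $\cX_{\Z_{(p)}}$ and have no common zero above the boundary. Let $\mathcal C$ be the horizontal part of their intersection cycle. Proposition \ref{prop:RR} applies to its components. So it suffices to prove that
\begin{equation}\label{eq:restrict}
k^{D-1}\langle\ach_2(\omega_G)\,\widehat c_1(\omega_G)^{D-1}\rangle\approx_p\langle\ach_2(\omega_G|_{\mathcal C})\rangle .
\end{equation}

Use \eqref{eq:mou} to express $\ch_2=h_2-\frac12h_1^2$ through monomials on projective bundles. The geometric terms satisfy \eqref{eq:restrict} trivially. In the other terms, use the truncations $\max(u,-C\log T)$, with $T$ so large that $g_B<T$ on a fixed neighborhood $U$ of $\mathcal C(\C)$.

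On $\{g_B<T\}$, the resulting combination of curvature currents pushes forward to the form $\ch_2(\omega_G)$. This form is zero. Indeed, up to sign the curvatures of $\omega_G$ and its dual are $\vartheta^*\wedge\vartheta$ and $\vartheta\wedge\vartheta^*$, for the Kodaira--Spencer map $\vartheta$. The traces of their squares are opposite, and by duality they are also equal.

By \eqref{eq:mass}, we may therefore give $(\det\omega_G)^k$ any fixed continuous semipositive metric, with an error $O(\log^2T/T)$. Choose one for which $\max_i\|f_i\|=1$ outside $U$.

Now intersect successively with the $f_i$. Vertical cycles above $p$ do not occur or contribute zero, by Theorem \ref{thm:lat} and Lemma \ref{lem:pol}. Those above other primes contribute $\approx_p0$. The archimedean terms are integrals of $\log\|f_i\|$ over $f_1=\dots=f_{i-1}=0$, against the above current times the $(D-1-i)$-th power of the curvature of $(\det\omega_G)^k$.

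These integrals vanish over $U$, where the current is zero. Outside $U$, the metric is pulled back from the Weil metric on $\PP^{D-1-i}$ by $(f_i:\dots:f_{D-1})$. The top power of its curvature is supported where $\|f_i\|=1$, so the integrals vanish there too. Letting $T\to\infty$ proves \eqref{eq:restrict}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chern}]
Fix an ordering. By Lemma \ref{lem:det} and \eqref{eq:change}, there are numbers $t_\sigma^R$ with $\Lambda_R(c_{1,\sigma}\beta)=t_\sigma^R\int\beta$. The form
\[
\alpha\mapsto\Lambda_R(\alpha)-\Lambda_\cG(\alpha)-\sum_\sigma t_\sigma^R\int\partial_\sigma\alpha
\]
vanishes on the multiples of each $c_{1,\sigma}$. By \eqref{eq:wall} and Proposition \ref{prop:wall}, it tends to zero on wall monomials. As $P^{D+1}$ has finite dimension, Lemma \ref{lem:alt} shows that it equals $\sum_\sigma\kappa_\sigma^R\int\partial_\sigma'\alpha+o(1)$, with $\kappa_\sigma^R=0$ unless $\sigma$ is indefinite.

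Put $m_\tau=\int e_{n-1,\tau}\beta$. Using \eqref{eq:tam}, \eqref{eq:change} and \eqref{eq:der}, we obtain for $n\ge2$
\begin{equation}\label{eq:limit}
\Lambda(c_{n,\sigma}\beta)=\Big(\frac{H_{n-1}}2+\kappa_\sigma^R\Big)m_\sigma-\sum_\tau b_{n,R}(\sigma,\tau)m_\tau+o(1).
\end{equation}
The series $b_{n,R}$ converge absolutely. Taking $n=2$ and $\beta=\lambda^{D-1}$ shows that $\kappa_\sigma^R$ converges too. Define $k_\sigma$ by writing the mean of its limit over all orderings as
\[
k_\sigma-\gamma-\log2\pi+\frac12\sum_{\tau\ne\sigma}\mu(\sigma,\tau),
\]
where $\gamma$ is Euler's constant.

Let $b=\sum_\tau m_\tau a_{\sigma,\tau}$, so that $b(g)=a(g^{-1})$. Since $\sum_\tau a_{\sigma,\tau}=1$,
\[
\log f(b)=\sum_{\tau\ne\sigma}\mu(\sigma,\tau)(m_\sigma-m_\tau).
\]
Each $\tau\ne\sigma$ follows $\sigma$ in half of the orderings. The mean of \eqref{eq:limit} therefore gives
\[
\overline\Lambda(c_{n,\sigma}\beta)=\sum_\eta b(\eta)\Big(\frac{L'(n,\eta)}{L(n,\eta)}+\frac{\log f_\eta}2\Big)+\Big(\frac{H_{n-1}}2+k_\sigma-\gamma-\log2\pi\Big)b(1).
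\]
We have $m_{\bar\tau}=(-1)^nm_\tau$. So complex conjugation acts by $(-1)^n$ in each $\eta$ that occurs, and the functional equation reads
\[
-\frac{L'(1-n,\bar\eta)}{L(1-n,\bar\eta)}=\frac{L'(n,\eta)}{L(n,\eta)}+\log f_\eta+\eta(1)\,(H_{n-1}-\gamma-\log2\pi).
\]
This proves the formula.

For the last assertion we may assume $D\ge1$. Take $n=2$ and $\beta=\lambda^{D-1}$, so that
\[
m_\tau=\frac{r_\tau s_\tau}{2D}\int\lambda^D .
\]
The sum over $\sigma\in\Psi$ of the functions $a$ is the constant $\frac12\int\lambda^D$. Hence
\[
\sum_\sigma\overline\Lambda(c_{2,\sigma}\lambda^{D-1})=\bigg[-\frac12\Big(\frac{\zeta'(-1)}{\zeta(-1)}+\frac12\Big)+\frac1{2D}\sum_\sigma r_\sigma s_\sigma k_\sigma\bigg]\int\lambda^D .
\]
By Lemma \ref{lem:pol}, the left side is $\approx_p\langle\ach_2(\omega_G)\widehat c_1(\omega_G)^{D-1}\rangle$. Now apply Lemma \ref{lem:curve}.
\end{proof}

\section{Faltings heights}

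We identify the constants $\bar t_\sigma$ with CM heights, and then prove the theorems of the introduction.

\subsection{The CM contribution}

Put $\epsilon_\tau=r_\tau-s_\tau$, and
\[
a_\epsilon(g)=\frac12\sum_{\sigma\in\Psi}\epsilon_\sigma\epsilon_{g\sigma},\qquad\text{so that}\qquad a_1=\frac{dN}2+\frac{a_\epsilon}N .
\]
For a CM type $\Phi$, let $\epsilon^\Phi$ be $1$ on $\Phi$ and $-1$ on $\bar\Phi$. Then $a_\Phi=\frac d2+a_{\epsilon^\Phi}$.

\begin{proposition}\label{prop:CM}
The function $a_\epsilon^0$ is a rational combination of the $a^0_{\epsilon^\Phi}$. For good $p$,
\[
\sum_{\sigma\in\Psi}\epsilon_\sigma\bar t_\sigma\approx_p\hgt(a_\epsilon).
\]
\end{proposition}

\begin{proof}
We work modulo $\approx_p$. By weak approximation, an abelian variety of type $(\co_E,\Phi)$ has a compatible polarization of degree prime to $p$. Any two such varieties are related by an $\co_E$-linear isogeny of degree prime to $p$, and their polarizations then differ by an element of $F$ prime to $p$. So the value of $\bar t_\sigma$ for them is a well defined class $t_\sigma(\Phi)$.

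Galois conjugation gives $t_{g\sigma}(g\Phi)=t_\sigma(\Phi)$. Lemma \ref{lem:pol} gives $t_{\bar\sigma}(\Phi)=-t_\sigma(\Phi)$, and also
\begin{equation}\label{eq:vertex}
\sum_{\sigma\in\Psi}\epsilon^\Phi_\sigma t_\sigma(\Phi)=\hgt(a_\Phi)+\frac d2\log2\pi=\hgt(a_{\epsilon^\Phi}).
\end{equation}

Write $\epsilon=\sum_{i=1}^N\epsilon^{\Phi_i}$ in any way. Since $p$ is good, $L\otimes\Z_p$ has an orthogonal $\co_E\otimes\Z_p$-basis. Choosing vectors one at a time by weak approximation, we find an orthogonal basis of $L\otimes\Z_{(p)}$ whose signs at the real places are given by the $\Phi_i$. It defines a point of $X$ where $A$ is related to a polarized product of types $\Phi_1,\dots,\Phi_N$ by an isogeny of degree prime to $p$. By Lemma \ref{lem:det},
\[
\bar t_\sigma=\sum_it_\sigma(\Phi_i).
\]

Apply this to the Shimura variety of rank two through a product of types $\Phi_1,\Phi_2$. It shows that $t_\sigma(\Phi_1)+t_\sigma(\Phi_2)$ depends only on $\epsilon^{\Phi_1}+\epsilon^{\Phi_2}$. So $t_\sigma(\Phi)$ is an affine function of $\epsilon^\Phi$, and being odd it is linear.

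Consequently $\sum_\sigma\epsilon_\sigma\bar t_\sigma$ is the value at $(\epsilon_\sigma)_{\sigma\in\Psi}$ of a quadratic form that depends only on $E$. The same is true of $a^0_\epsilon$. In both forms the diagonal coefficients are independent of $\sigma$, by Galois invariance.

Every rational symmetric matrix is a diagonal matrix of trace zero plus a rational combination of the matrices $(\epsilon_\sigma^\Phi\epsilon_\tau^\Phi)$. So the values of the two forms at $\epsilon$ are the same combination of their values at the $\epsilon^\Phi$. Conclude by \eqref{eq:vertex}.
\end{proof}

\subsection{Unitary Shimura varieties}

\begin{proof}[Proof of Theorem \ref{C}]
Let $p$ be good. Assume first that $X$ is compact or $d(N-1)\ge2$. By \eqref{eq:beta}, \eqref{eq:norm} and Lemma \ref{lem:pol},
\[
h^\Falt(X)+\frac{dN}2\log2\pi\approx_p\sum_{\sigma,n}\overline\Lambda(c_{n,\sigma}\beta_{n,\sigma}).
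\]
Apply $\partial_\sigma$ and $\partial_\sigma'$ to \eqref{eq:beta}, and integrate. By \eqref{eq:der},
\[
\int\beta_{1,\sigma}=\frac{\epsilon_\sigma}N,\qquad\sum_{n\ge2}\int e_{n-1,\sigma}\,\beta_{n,\sigma}=\frac{2r_\sigma s_\sigma}N .
\]
By Lemma \ref{lem:det} and Proposition \ref{prop:CM}, the sum of the terms with $n=1$ is $\approx_p\hgt(a_1)+\frac{dN}2\log2\pi$. By Theorem \ref{thm:chern}, the other terms have sum
\[
\sum_{n=2}^N\Big(\tilde Z(1-n,a_n)-\frac{H_{n-1}}2a_n(1)\Big)+\frac2N\sum_\sigma r_\sigma s_\sigma k_\sigma ,
\]
and the last sum is $\approx_p0$. Thus the two sides of Theorem \ref{C} agree modulo $\approx_p$.

The only remaining case is $d=1$ and $N=2$, with $X$ not compact. Then $L\otimes\Z_{(p)}$ is hyperbolic, and $X$ is a modular curve. After a finite cover, $A$ is related to the square of the universal elliptic curve by an isogeny of degree prime to $p$. In view of \eqref{eq:hilb} below, the same congruence follows from the theorem of Bost and K\"uhn \cite{Kuh}, which is Theorem \ref{B} for $d=1$.

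Logarithms of primes are linearly independent over $\Q$, so the congruences for all good $p$ prove the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Replacing $r$ by the $r^\Phi$ changes the signs of the $\epsilon_\sigma$, for $\sigma\in\Psi$, in all possible ways. The mean of $a_1^0$ is therefore
\[
\frac{dN}2+\frac1{2dN}\Big(\sum_{\sigma\in\Psi}\epsilon_\sigma^2\Big)\Ind_F^\Q\chi .
\]
By \eqref{eq:avg}, the right side of Theorem \ref{C} has mean zero.
\end{proof}

\subsection{Hilbert modular varieties}

We first compute $h^\Col(r)$ when $N=2$ and all $r_\tau=1$. Modulo the $c_{1,\sigma}$, we have $x_\sigma=y_\sigma$, $c_{2,\sigma}=x_\sigma^2$ and $\lambda=2\sum x_\sigma$. The left side of \eqref{eq:beta} becomes
\[
2\sum_{\sum j_\sigma=d+1}\ \prod_\sigma\frac{x_\sigma^{j_\sigma}}{j_\sigma!}.
\]
Monomials divisible by a product of two squares do not contribute to $a_2$. The others are $x_\sigma^2\prod_{\rho\ne\sigma}x_\rho$, with coefficient $1$, and $x_\sigma^3\prod_{\rho\ne\sigma,\tau}x_\rho$ for $\tau\ne\sigma$, with coefficient $\frac13$.

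So $\sigma$ contributes $1$ to $a_2(g)$ if $g$ fixes $\sigma|_F$, and $\frac13$ otherwise. Thus $a_2=\frac23\Ind_F^\Q1+\frac d3$. Also $a_1=d$, and we obtain
\begin{equation}\label{eq:hilb}
h^\Col(r)=-\frac23\cdot\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac d3\cdot\frac{\zeta'(-1)}{\zeta(-1)}-\frac13\log D_F-\frac d2-d\log2\pi .
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}]
Let $A_0$ be the universal abelian scheme over a connected Hilbert modular variety $X$. Given any prime $p$, choose a CM extension $E/F$ unramified above $p$, and an $\co_F$-linear polarization of $A_0$ of degree prime to $p$.

The form $\mathrm{Tr}_{E/F}(x\bar y)$ gives $A=A_0\otimes_{\co_F}\co_E$ a polarization of degree prime to $p$. The signature has all $r_\tau=1$, and $\mathcal D$ is the same product of $d$ half planes that uniformizes $X$. So, up to finite covers, $X$ is a unitary Shimura variety $X'$ for which $p$ is good.

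There is an isogeny $A_0^2\to A$ of degree prime to $p$. As $a_1$ is constant, Theorem \ref{C} gives
\[
2h^\Falt(X)\approx_ph^\Falt(X')\approx_ph^\Col(r).
\]
By \eqref{eq:hilb}, the right side depends only on $F$. Since $p$ was arbitrary, $2h^\Falt(X)=h^\Col(r)$.
\end{proof}

\begin{thebibliography}{AGHMP}

\bibitem[AGHMP]{AGHMP} F.~Andreatta, E.~Z.~Goren, B.~Howard, K.~Madapusi Pera, \emph{Faltings heights of abelian varieties with complex multiplication}, Ann. of Math. \textbf{187} (2018), 391--531.

\bibitem[ALB]{ALB} J.~Ansch\"utz, A.-C.~Le Bras, \emph{Prismatic Dieudonn\'e theory}, Forum Math. Pi \textbf{11} (2023).

\bibitem[Aut]{Aut} P.~Autissier, \emph{Un lemme matriciel effectif pour les vari\'et\'es ab\'eliennes principalement polaris\'ees}, Rev. Mat. Iberoam. \textbf{29} (2013).

\bibitem[BF]{BF} R.~Berman, G.~Freixas i Montplet, \emph{An arithmetic Hilbert--Samuel theorem for singular hermitian line bundles and cusp forms}, Compos. Math. \textbf{150} (2014).

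\bibitem[Bor]{Bor} A.~Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ec. Norm. Sup. \textbf{7} (1974).

\bibitem[Bos]{Bos} J.-B.~Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, Ast\'erisque \textbf{237} (1996).

\bibitem[BBK]{BBK} J.~H.~Bruinier, J.~I.~Burgos Gil, U.~K\"uhn, \emph{Borcherds products and arithmetic intersection theory on Hilbert modular surfaces}, Duke Math. J. \textbf{139} (2007).

\bibitem[BH]{BH} J.~H.~Bruinier, B.~Howard, \emph{Arithmetic volumes of unitary Shimura varieties}, arXiv:2105.11274.

\bibitem[BKK]{BKK} J.~I.~Burgos Gil, J.~Kramer, U.~K\"uhn, \emph{Cohomological arithmetic Chow rings}, J. Inst. Math. Jussieu \textbf{6} (2007).

\bibitem[Col]{Col} P.~Colmez, \emph{P\'eriodes des vari\'et\'es ab\'eliennes \`a multiplication complexe}, Ann. of Math. \textbf{138} (1993).

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

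\bibitem[Dem]{Dem} J.-P.~Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992).

\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FYZ]{FYZ} T.~Feng, Z.~Yun, W.~Zhang, \emph{Arithmetic volumes of moduli stacks of shtukas}, arXiv:2601.18557.

\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[Gau]{Gau} \'E.~Gaudron, \emph{Some explicit computations in Arakelov geometry of abelian varieties}, J. Ramanujan Math. Soc. \textbf{34} (2019).

\bibitem[GRS]{GRS} H.~Gillet, D.~R\"ossler, C.~Soul\'e, \emph{An arithmetic Riemann--Roch theorem in higher degrees}, Ann. Inst. Fourier \textbf{58} (2008).

\bibitem[GS]{GS} H.~Gillet, C.~Soul\'e, \emph{On the arithmetic Chern character}, arXiv:1201.4968.

\bibitem[Guo]{Guo} Z.~Guo, \emph{Modular heights of unitary Shimura varieties III: proof of the main theorem}, arXiv:2606.19158.

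\bibitem[K\"oh]{Koh} K.~K\"ohler, \emph{A Hirzebruch proportionality principle in Arakelov geometry}, arXiv:math/0105102.

\bibitem[KRY]{KRY} S.~Kudla, M.~Rapoport, T.~Yang, \emph{Modular forms and special cycles on Shimura curves}, Ann. of Math. Studies 161, 2006.

\bibitem[K\"uh]{Kuh} U.~K\"uhn, \emph{Generalized arithmetic intersection numbers}, J. Reine Angew. Math. \textbf{534} (2001).

\bibitem[Lan]{Lan} K.-W.~Lan, \emph{Compactifications of PEL-type Shimura varieties in ramified characteristics}, Forum Math. Sigma \textbf{4} (2016).

\bibitem[Lau]{Lau} E.~Lau, \emph{Dieudonn\'e theory over semiperfect rings and perfectoid rings}, Compos. Math. \textbf{154} (2018).

\bibitem[MP]{MP} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup. \textbf{52} (2019).

\bibitem[MR1]{MR1} V.~Maillot, D.~R\"ossler, \emph{Conjectures sur les d\'eriv\'ees logarithmiques des fonctions $L$ d'Artin aux entiers n\'egatifs}, Math. Res. Lett. \textbf{9} (2002).

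\bibitem[MR2]{MR2} V.~Maillot, D.~R\"ossler, \emph{Conjectures on the logarithmic derivatives of Artin $L$-functions II}, arXiv:1808.03068.

\bibitem[Mou]{Mou} C.~Mourougane, \emph{Computations of Bott--Chern classes on $\PP(E)$}, Duke Math. J. \textbf{124} (2004).

\bibitem[Mum]{Mum} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. \textbf{42} (1977).

\bibitem[PS]{PS} V.~Pilloni, B.~Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'ebec \textbf{40} (2016).

\bibitem[Sch]{Sch} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015).

\bibitem[SW]{SW} P.~Scholze, J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207, 2020.

\bibitem[Tam]{Tam} H.~Tamvakis, \emph{Bott--Chern forms and arithmetic intersections}, Enseign. Math. \textbf{43} (1997).

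\bibitem[Tan]{Tan} S.~Tang, \emph{Concentration theorem and relative fixed point formula of Lefschetz type in Arakelov geometry}, J. Reine Angew. Math. \textbf{665} (2012).

\bibitem[Yua]{Yua} X.~Yuan, \emph{Modular heights of quaternionic Shimura curves}, arXiv:2205.13995.

\bibitem[YZ]{YZ} X.~Yuan, S.-W.~Zhang, \emph{On the averaged Colmez conjecture}, Ann. of Math. \textbf{187} (2018), 533--638.

\bibitem[Zha]{Zha} S.-W.~Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. \textbf{8} (1995).

\end{thebibliography}

\end{document}
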